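\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\Ks}{K^{\mathrm{sep}}}
\newcommand{\NT}{\mathrm{NT}}
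\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{subsection}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[subsection]
\newtheorem{ex}[defi]{Example}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}

\title{Non-degeneracy of $p$-adic heights over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setcounter{tocdepth}{2}
\begin{abstract}
Schneider conjectured that the cyclotomic $p$-adic height pairing of an abelian variety with ordinary reduction over a number field is non-degenerate. We prove the counterpart of this conjecture over global function fields of characteristic~$p$, where the cyclotomic tower is that of Carlitz. Nothing is assumed on the abelian variety beyond the ordinarity needed to define the pairing.

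The result follows from a description of all the relations between heights. The $\Qp$-linear relations are those forced by symmetry and by endomorphisms, and heights that satisfy no such relation are algebraically independent.
\end{abstract}

\tableofcontents

\section{Introduction}

The N\'eron--Tate pairing on a Mordell--Weil group is non-degenerate because it is positive. No such argument is available for the $p$-adic height pairings, constructed by Schneider~\cite{Sch82} and by Mazur and Tate~\cite{MT83}. Schneider conjectured that the pairing attached to the cyclotomic $\Zp$-extension of a number field is nevertheless non-degenerate when the reduction above $p$ is good and ordinary~\cite{Sch82,Sch85}. This is still open for elliptic curves over $\Q$. The classical evidence is a theorem of Bertrand~\cite{Ber82}, which concerns the height of a single point on a curve with complex multiplication.

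The same question arises in characteristic~$p$. Let $v$ be a finite place of $\F_q(t)$. The $v$-power torsion points of the Carlitz module generate a cyclotomic tower, whose pro-$p$ part has the $1$-units at $v$ as Galois group. Papanikolas introduced the corresponding height pairings over finite separable extensions of $\F_q(t)$, first for elliptic curves~\cite{Pap00} and then for abelian varieties~\cite{Pap02}. He related their kernels to universal norms, and he proved non-degeneracy for elliptic curves under additional hypotheses~\cite[\S\S 7--8]{Pap00}. To our knowledge, the general case has remained open. We settle it here.

We first describe the space in which heights take their values. For a field $L$ of characteristic~$p$, we put
\[
\UU(L) = \Qp \otimes_{\Zp} \varprojlim_n L^\times/(L^\times)^{p^n}.
\]
Let $k$ be a global function field and let $v$ be a place of $k$. We set $\Gamma_v = \UU(k_v)$, and we let $Z_v \subseteq \Gamma_v$ be the $\Qp$-span of $k^\times$. By class field theory, $\Gamma_v$ is the Galois group of the maximal abelian pro-$p$ extension of $k$ unramified outside $v$, tensored with $\Qp$. The subspace $Z_v$ is spanned by the Frobenius elements. The Carlitz tower corresponds to the quotient of $\Gamma_v$ by the Frobenius at infinity.

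Let now $K/k$ be a finite separable extension, and let $A$ be a polarized abelian variety over $K$ with ordinary reduction at all places above $v$. Toric parts are allowed in the reduction. The construction of Mazur and Tate, recalled in Subsection~\ref{ssec:MT}, gives a symmetric pairing
\[
h : A(K) \times A(K) \longrightarrow \Gamma_v .
\]
Its composite with the valuation is a multiple of the N\'eron--Tate pairing. However, the valuation does not descend to the quotient of $\Gamma_v$ by a Frobenius element, so positivity says nothing about the Carlitz tower. Our first theorem shows that one may in fact divide out all the Frobenius elements at once.

\begin{thmintro}
\label{thintro:schneider}
Let $P_1, \ldots, P_r$ be a basis of $\Q \otimes A(K)$. Then the regulator $\det\big(h(P_i,P_j)\big)$ is nonzero in $\Sym^r(\Gamma_v/Z_v)$.

In particular, for every subspace $Z \subseteq Z_v$, the pairing on $\Qp \otimes A(K)$ with values in $\Gamma_v/Z$ is non-degenerate and has a nonzero regulator. This applies to the pairing of the Carlitz tower.
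\end{thmintro}

We derive this from a more precise statement, in which we take $K = k$. We write $M = \Qp \otimes A(K)$ and $R = \Qp \otimes \End_K(A)$, and we denote the Rosati involution by $a \mapsto a^\dagger$. By functoriality, $h$ factors through the space
\[
S = (M \otimes_{\Qp} M) \,\big/\, \big\langle\, P \otimes Q - Q \otimes P,\ \ aP \otimes Q - P \otimes a^\dagger Q \ :\ P, Q \in M,\ a \in R \,\big\rangle .
\]
There are no further relations.

\begin{thmintro}
\label{thintro:linear}
Let $A$ be a polarized abelian variety over a global function field $K$, with ordinary reduction at a place $v$. Then the map $S \to \Gamma_v/Z_v$ induced by $h$ is injective.
\end{thmintro}

When $P$ and $Q$ reduce to the origin at $v$, the class of $h(P,Q)$ modulo $Z_v$ is represented by an element $\sigma(P,Q)$ of $K_v^\times$, which is well defined up to $K^\times$. For an elliptic curve, it is a quotient of values of the sigma function of~\cite{MT91}. Since $K_v$ is a field, we can also ask for the algebraic relations between these elements.

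\begin{thmintro}
\label{thintro:algebraic}
In the situation of Theorem~\ref{thintro:linear}, let $P_1, Q_1, \ldots, P_m, Q_m$ be points of $A(K)$ which reduce to the origin at $v$. If the classes of the $P_i \otimes Q_i$ in $S$ are linearly independent over $\Q$, then $\sigma(P_1,Q_1), \ldots, \sigma(P_m,Q_m)$ are algebraically independent over $K$.
\end{thmintro}

These theorems hold for every $p$, and isotrivial factors are allowed. They concern the Mordell--Weil group only, and we claim nothing about Selmer groups. The method is specific to characteristic~$p$.

Section~\ref{sec:height} recalls the definition of $h$ and illustrates the statements. In Section~\ref{sec:galois}, we show that $\sigma(P,Q)$ is separable algebraic over $K$ modulo $p^n$-th powers, for every $n$. The absolute Galois group of $K$ can therefore act on heights, and a relation modulo $Z_v$ produces an invariant. In Section~\ref{sec:isocrystals}, we prove that the Galois action on the division points of $A(K)$ is as large as the endomorphisms allow. The main input is a theorem of Tsuzuki~\cite{Tsu23} and D'Addezio~\cite{DAd23} on $F$-isocrystals. Section~\ref{sec:relations} concludes by showing that no nontrivial invariant exists.

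Several ideas come from earlier work. The use of the Verschiebung to build theta functions goes back to~\cite{Nor85,MT91}. Voloch~\cite{Vol96} used the Galois action on classes modulo $p^n$-th powers to prove that the Tate period is transcendental. The passage from $K_v$ back to $K$ by separability is in the spirit of~\cite{MvdP86,Kis93}. The Kummer theory of Section~\ref{sec:isocrystals} follows the pattern of Ribet~\cite{Rib79}. Its Proposition~\ref{prop:lifts}.(1) is essentially due to Ambrosi~\cite{Amb23}, and related questions were studied by R\"ossler~\cite{Ros20}.

\paragraph{Notation.}

A global function field is the function field of a curve over a finite field of characteristic~$p$. We fix a separable closure $\Ks$ inside an algebraic closure $\bar K$ of $K$, and we set $G = \Gal(\Ks/K) = \mathrm{Aut}(\bar K/K)$. The completion of $K$ at a place $w$ is $K_w$, with ring of integers $\cO_w$.

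We write $\UU(L)$ additively, and $[x]$ is the class of $x \in L^\times$. Since $p$-th roots are unique in $L$, the module $\varprojlim_n L^\times/(L^\times)^{p^n}$ has no torsion, so it embeds into $\UU(L)$.

The dual of $A$ is $A'$, the dual of a homomorphism $a$ is $a'$, and the polarization is $\lambda : A \to A'$. We put $T_pA = \varprojlim_n A[p^n](\bar K)$.

\section{The height pairing}
\label{sec:height}

\subsection{The construction of Mazur and Tate}
\label{ssec:MT}

In this subsection, $K/k$, $v$ and $A$ are as in Theorem~\ref{thintro:schneider}.

\paragraph{The id\`ele class character.}

We define $\rho_v : k_v^\times \to \Gamma_v$ by $\rho_v(x) = [x]$. For a place $u \neq v$ of $k$, we choose a nonconstant $g_u \in k^\times$ whose divisor is supported on $\{u,v\}$. It exists because the class number is finite. We set
\[
\rho_u(x) = - \frac{\ord_u(x)}{\ord_u(g_u)} \, [g_u] \qquad (x \in k_u^\times).
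\]
Every element of $k^\times$ has a power in the group generated by the $g_u$. Hence $\sum_u \rho_u$ vanishes on $k^\times$, and the $[g_u]$ span $Z_v$. For a place $w$ of $K$ above a place $u$ of $k$, we put $\rho_w = \rho_u \circ N_{K_w/k_u}$.

\paragraph{Biextensions.}

Let $\cP$ be the Poincar\'e biextension of $A \times A'$ by $\Gm$, and let $\cP(x,y)$ be its fibre over $(x,y)$. If $z_1$ and $z_2$ lie in the same fibre, we write $z_1/z_2$ for their ratio in $\Gm$. There are canonical isomorphisms of biextensions
\begin{equation}
\label{eq:canonical}
\cP(ax, y) \simeq \cP(x, a'y) \qquad \text{and} \qquad \cP(x_1, \lambda x_2) \simeq \cP(x_2, \lambda x_1).
\end{equation}
The first one holds for any homomorphism $a$ between abelian varieties, with the appropriate Poincar\'e biextension on each side.

A morphism from a product of abelian varieties to $\Gm$ is constant. It follows that a morphism between two such biextensions is determined by its effect on the abelian varieties and on $\Gm$. We call this property \emph{rigidity}.

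\paragraph{Local splittings.}

For a place $w$ of $K$, let $\cA$ and $\cA'$ be the identity components of the N\'eron models over $\cO_w$. Biextensions of $A \times A'$ by $\Gm$, and morphisms between them, extend uniquely to $\cA \times \cA'$ \cite[Expos\'e~VIII, 7.1]{SGA7}.

The reduction at $w$ is \emph{ordinary} if the special fibre of $\cA$ is an extension of an ordinary abelian variety by a torus. The formal groups $\hat\cA$ and $\hat\cA'$ are then of multiplicative type, so every bihomomorphism $\hat\cA \times \hat\cA' \to \hat{\mathbb{G}}_m$ is trivial. Mazur and Tate show that the formal completion of $\cP$ has a biadditive section $s_w$ over $\hat\cA \times \hat\cA'$, which is necessarily unique~\cite[\S 1.9, \S 5.11]{MT83}.

By \cite[\S 1.5]{MT83}, there is for each $w$ a unique map $\psi_w : \cP(K_w) \to \Gamma_v$ with the following properties:
\begin{itemize}
\item it is additive for both partial group laws, and $\psi_w(cz) = \rho_w(c) + \psi_w(z)$ for $c \in K_w^\times$;
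\item it vanishes on $\cP(\cO_w)$ if $w \nmid v$, and on the values of $s_w$ if $w \mid v$.
\end{itemize}

\begin{defi}
For $P, Q \in A(K)$, we choose $z \in \cP(K)$ above $(P, \lambda Q)$ and we set $h(P,Q) = \sum_w \psi_w(z)$. If $P$ and $Q$ reduce to the origin at a place $w \mid v$, we also set
\[
\sigma_w(P,Q) = z/s_w(P, \lambda Q) \in K_w^\times .
\]
\end{defi}

The height does not depend on $z$, while another choice of $z$ multiplies all the $\sigma_w(P,Q)$ by the same element of $K^\times$. The isomorphisms~\eqref{eq:canonical} and the uniqueness of the $\psi_w$ give $h(P,Q) = h(Q,P)$ and $h(aP,Q) = h(P,a^\dagger Q)$.

For $w \nmid v$, the values of $\psi_w$ are rational multiples of values of $\rho_w$, so they lie in $Z_v$. For points reducing to the origin at all places above $v$, we thus have
\begin{equation}
\label{eq:hsigma}
h(P,Q) \equiv \sum_{w \mid v} \big[ N_{K_w/k_v}\, \sigma_w(P,Q) \big] \pmod{Z_v}.
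\end{equation}
These points form a subgroup of finite index in $A(K)$. When $K = k$, we write $s$ and $\sigma$ for $s_v$ and $\sigma_v$.

\subsection{A first look at elliptic curves}

The examples below, in which $K = k$, are not used in the proofs.

\begin{ex}
Let $A$ be a non-isotrivial elliptic curve, so that $R = \Qp$ and $S = \Sym^2 M$. We assume that $p$ is odd, and we let $\sigma(P)$ denote the sigma function of~\cite{MT91}, taken with respect to a $K$-rational differential. Up to $K^\times$, the element $\sigma(P,Q)^{\pm 1}$ equals $\sigma(P+Q)/\sigma(P)\sigma(Q)$, and $\sigma(2P)$ equals $\sigma(P)^4$. Let $P_1, \ldots, P_r$ be independent points reducing to the origin. Theorem~\ref{thintro:algebraic} says that the $r(r+1)/2$ elements $\sigma(P_i)$ and $\sigma(P_i + P_j)$, with $i<j$, are algebraically independent over~$K$.
\end{ex}

\begin{ex}
Let $A$ be a constant ordinary elliptic curve. Then $R = \Qp \times \Qp$, and the Rosati involution exchanges the factors. We get a decomposition $M = M_1 \oplus M_2$ into two subspaces which are isotropic for $h$, and $S = M_1 \otimes M_2$. One factor of $R$ kills the \'etale part of $A[p^\infty]$, and the other one kills the connected part. This phenomenon is the reason for the idempotent $e$ in Section~\ref{sec:isocrystals}.
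\end{ex}

\begin{ex}
The mechanism of the proof can be seen on a Tate curve with parameter $\mathbf q$. There, heights are built from $\theta(u) = (1-u)\prod_{n \geq 1} (1 - \mathbf q^n u)(1 - \mathbf q^n u^{-1})$, which satisfies
\[
\theta(\mathbf q^a u) = (-u)^{-a}\, \mathbf q^{-a(a-1)/2}\, \theta(u).
\]
Modulo $p^n$-th powers, the Galois group will act as if it replaced the parameter $u$ of a point by $\mathbf q^a u$. If a product of theta values is invariant, the terms which are linear in the exponents $a$ give a relation between the parameters, and hence between the points.
\end{ex}

\section{Letting the Galois group act on heights}
\label{sec:galois}

Until the end of Subsection~\ref{ssec:algebraic}, we take $K = k$. The groups $A(K)$ and $A'(K)$ are finitely generated. We fix an integer $N \geq 1$ such that $\Lambda = N \cdot A(K)$ and $\Lambda' = N \cdot A'(K)$ are torsion-free and reduce to the origin at $v$. These lattices are stable under endomorphisms, and $\lambda\Lambda \subseteq \Lambda'$.

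By choosing lifts on bases and using the partial group laws, we obtain a biadditive map $z : \Lambda \times \Lambda' \to \cP(K)$ with $z(P,Q) \in \cP(P,Q)$. We use it to define $\sigma$, which becomes bimultiplicative on $\Lambda \times \Lambda$.

\subsection{A pairing on division points}

\paragraph{The Verschiebung.}

Let $A_n$, $A'_n$ and $\cP_n$ be the pullbacks of $A$, $A'$ and $\cP$ by the $p^n$-th power map of $K$. We write $F^n : A \to A_n$ for the Frobenius and $V^n : A_n \to A$ for the Verschiebung, and similarly for $A'$. Since $\hat\cA$ is of multiplicative type, $V^n$ induces an isomorphism between the formal groups over $\cO_v$. In particular $V^n$ is \'etale, and the same holds for $A'$.

The isogeny $V^n$ of $A$ is dual to the isogeny $F^n$ of $A'$. Therefore
\[
(V^n \times V^n)^* \cP \simeq (1 \times F^nV^n)^* \cP_n = (1 \times p^n)^* \cP_n \simeq \cP_n^{\otimes p^n}.
\]
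In other words, there is a morphism of biextensions $\pi_n : \cP_n \to \cP$ which covers $V^n \times V^n$ and satisfies $\pi_n(c z_n) = c^{p^n} \pi_n(z_n)$ for $c$ in $\Gm$. By rigidity, it is compatible with~\eqref{eq:canonical}, and $\pi_{n+1}$ is the composite of $\pi_n$ with the $n$-th Frobenius pullback of $\pi_1$.

\paragraph{Division points.}

Let $\widetilde\Lambda$ be the group of sequences $\xi = (\xi_n)_{n \geq 0}$ in $A(\bar K)$ such that $\xi_0 \in \Lambda$ and $p\,\xi_{n+1} = \xi_n$. It is an extension of $\Lambda$ by $T_pA$. We set
\[
\widehat\Lambda = \varprojlim_n \widetilde\Lambda/p^n\widetilde\Lambda, \qquad X = \Qp \otimes_{\Zp} \widehat\Lambda, \qquad T = \Qp \otimes_{\Zp} T_pA .
\]
The exact sequence
\[
0 \longrightarrow T \longrightarrow X \longrightarrow M \longrightarrow 0
\]
carries commuting actions of $G$ and $R$, and $G$ acts trivially on $M$. We add a prime for the same objects attached to $A'$.

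Let $\cG$ be the $p$-divisible group of the $1$-motive $[\Lambda \to A]$. By definition, $\cG[p^n]$ is the group scheme of pairs $(P,x) \in \Lambda \times A$ with $p^n x = P$, modulo the pairs $(p^nP, P)$ with $P \in \Lambda$. The map $\xi \mapsto (\xi_0,\xi_n)$ identifies $\widetilde\Lambda/p^n\widetilde\Lambda$ with $\cG[p^n](\bar K)$. We put
\[
X^\sep = \Qp \otimes_{\Zp} \varprojlim_n \cG[p^n](\Ks) \ \subseteq\ X .
\]

\paragraph{The pairing.}

Let $\xi \in \widetilde\Lambda$ and $\eta \in \widetilde\Lambda'$. We have $V^n(F^n\xi_n) = \xi_0$ and $V^n$ is \'etale, so $F^n\xi_n$ is rational over $\Ks$. The same is true of $F^n\eta_n$. We choose $z_n \in \cP_n(\Ks)$ above $(F^n\xi_n, F^n\eta_n)$, and we set
\[
\kappa_n(\xi,\eta) = z(\xi_0,\eta_0)/\pi_n(z_n) \ \in\ (\Ks)^\times/\big((\Ks)^\times\big)^{p^n}.
\]
This class does not depend on $z_n$. It is biadditive because $z$ and $\pi_n$ are, and $\kappa_{n+1}$ reduces to $\kappa_n$. In the limit, we obtain a $\Qp$-bilinear map $\kappa : X \times X' \to \UU(\Ks)$.

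\begin{defi}
We define $B : X \times X \to \UU(\Ks)$ by $B(\xi,\eta) = \kappa(\xi, \lambda\eta)$. We also view $B$ as a linear map on $X \otimes X$.
\end{defi}

\begin{lem}
\label{lem:formal}
\begin{enumerate}[label=(\arabic*)]
\item For $g \in G$ and $\xi, \eta \in X$, we have $B(g\xi, g\eta) = g B(\xi,\eta)$.
\item For $\xi \in X$, $\tau \in T$ and $a \in R$, we have $B(\tau,\xi) = B(\xi,\tau)$ and $B(\xi, a\tau) = B(a^\dagger\xi, \tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion holds because $z$ and $\pi_n$ are defined over $K$. For the second one, biadditivity forces $z(P,0)$ and $z(0,Q)$ to lie on the unit sections of $\cP$. The isomorphisms~\eqref{eq:canonical} preserve the unit sections and commute with $\pi_n$. This gives $\kappa(\tau, \lambda\xi) = \kappa(\xi,\lambda\tau)$, and also $\kappa(a\xi, \tau') = \kappa(\xi, a'\tau')$ for $a \in \End_K(A)$ and $\tau' \in T'$. We conclude by linearity, using $a'\lambda = \lambda a^\dagger$.
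\end{proof}

\subsection{Recovering the height}

We fix an embedding of $\bar K$ into an algebraic closure of $K_v$, and we let $\Omega$ be the separable closure of $K_v$ in it. An element of $K$ with valuation $1$ at $v$ is a $p$-basis of each of the fields $K$, $\Ks$, $K_v$ and $\Omega$. Hence the extension $\Omega/\Ks$ is separable. In particular, an element of $\Ks$ which is a $p^n$-th power in $\Omega$ is a $p^n$-th power in $\Ks$. It follows that
\begin{equation}
\label{eq:injective}
\UU(\Ks) \longrightarrow \UU(\Omega) \quad \text{is injective.}
\end{equation}

Let $P \in \Lambda$. The formal group of $A_n$ at $v$ has a unique point $x_n \in A_n(K_v)$ with $V^n x_n = P$. This point is algebraic over $K$, and we let $\iota(P) \in \widetilde\Lambda$ be the sequence such that $F^n\iota(P)_n = x_n$. The map $\iota$ is additive, so it extends to a linear section $\iota : M \to X$. It is not $G$-equivariant in general.

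\begin{prop}
\label{prop:local}
For $P, Q \in \Lambda$, the elements $\sigma(P,Q)$ and $\kappa_n(\iota P, \lambda\iota Q)$ have the same image in $\Omega^\times/(\Omega^\times)^{p^n}$. In particular, $[\sigma(P,Q)]$ and $B(\iota P, \iota Q)$ have the same image in $\UU(\Omega)$.
\end{prop}

\begin{proof}
Let $s^{(n)}$ be the $n$-th Frobenius pullback of $s$. The morphism $\pi_n$ extends over $\cO_v$. Thus $\pi_n \circ s^{(n)}$ and $s \circ (V^n \times V^n)$ are two biadditive sections of the pullback of $\cP$ to the formal groups of $A_n$ and $A'_n$. Their ratio is a bihomomorphism to $\hat{\mathbb{G}}_m$. It is trivial, since both formal groups are of multiplicative type.

The points $x_n = F^n \iota(P)_n$ and $y_n = F^n \lambda\iota(Q)_n$ lie in these formal groups. Hence
\[
s(P,\lambda Q) = \pi_n\big(s^{(n)}(x_n,y_n)\big).
\]
Over $\Omega$, we may compute $\kappa_n(\iota P, \lambda \iota Q)$ with $z_n = s^{(n)}(x_n,y_n)$. We then find $z(P,\lambda Q)/s(P,\lambda Q)$, which is $\sigma(P,Q)$.
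\end{proof}

\subsection{Detecting separable division points}

\begin{prop}
\label{prop:separable}
Let $\xi \in X$ be such that $B(\xi,\tau) = 0$ for all $\tau \in T$. Then $\xi \in X^\sep$.
\end{prop}

\begin{proof}
After scaling, we may assume that $\xi \in \widehat\Lambda$. We have $\lambda T = T'$, and the inverse limit defining $\UU(\Ks)$ has no torsion. So $\kappa_n(\xi,\tau') = 1$ for all $n$ and all $\tau' \in T_pA'$. We fix $n$ and replace $\xi$ by an element of $\widetilde\Lambda$ congruent to it modulo $p^n$. We have to show that $\xi_n \in A(\Ks)$.

Let $y$ be a point of the \'etale group $\ker(V^n : A'_n \to A')$. We can write $y = F^n\tau'_n$ with $\tau' \in T_pA'$. The group $E_y = \cP_n(\,\cdot\,, y)$ is an extension of $A_n$ by $\Gm$, defined over $\Ks$. By~\eqref{eq:canonical}, we have $\cP_n(F^nx, y) \simeq \cP(x,0)$. The unit section of $\cP$ therefore defines a homomorphism $f_y : A \to E_y$ over $\Ks$ which lifts $F^n$.

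The composite $\pi_n \circ f_y$ is a homomorphism from $A$ to $\cP(\,\cdot\,,0) = A \times \Gm$ which lifts $p^n$. Its component in $\Gm$ is trivial, so $\pi_n(f_y(\xi_n)) = z(\xi_0,0)$. We choose $z_n \in E_y(\Ks)$ above $F^n\xi_n$ and write $f_y(\xi_n) = c\, z_n$ with $c \in \bar K^\times$. Then $\kappa_n(\xi,\tau')$ is the class of $c^{p^n}$. This class is trivial, so $c \in \Ks$. We have shown that $f_y(\xi_n) \in E_y(\Ks)$ for all $y$.

It remains to see that $(f_y)_y : A \to \prod_y E_y$ is a closed immersion. Its kernel is contained in $\ker F^n$. On this group scheme, $f_y$ restricts to the character attached to $y$ by the Cartier duality between $\ker F^n$ and $\ker V^n$ \cite[\S 15]{Mum70}. Since $\ker V^n$ is \'etale, $\ker F^n$ is diagonalizable over $\Ks$, and these are all its characters. Their common kernel is trivial, as required.
\end{proof}

\section{Division points and $F$-isocrystals}
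\label{sec:isocrystals}

We now need to know that the Galois action on $X$ is large and that $X^\sep$ is small. Both statements involve the following idempotent. The algebra $R$ is semisimple, so the kernel of $R \to \End(T)$ is $(1-e)R$ for a unique central idempotent $e$. The connected part of $A[p^\infty]$ is Cartier dual to the \'etale part of $A'[p^\infty]$. Hence the annihilator in $R$ of this connected part is $(1-e^\dagger)R$. As $R$ acts faithfully on $A[p^\infty]$ up to isogeny, we get
\begin{equation}
\label{eq:idempotent}
(1-e)(1-e^\dagger) = 0. \tag{4.0.1}
\end{equation}

\subsection{The results we rely on}

Let $C$ be a smooth affine curve with function field $K$, small enough for $A$ to extend to an abelian scheme over $C$ with ordinary fibres. Then $\cG$ extends to $C$ as well.

For a $p$-divisible group $\cH$ over $C$, we let $\DD(\cH)$ be the dual of its Dieudonn\'e isocrystal. This gives a covariant exact functor from $p$-divisible groups up to isogeny to convergent $F$-isocrystals on $C$, and it is fully faithful~\cite{BM90}. \'Etale groups have slope $0$, and multiplicative groups have slope $-1$. The $F$-isocrystals of slope $0$ are equivalent to the continuous $\Qp$-representations of $\pi_1(C)$ \cite{Kat73,Cre87}. For $\cH$ \'etale, $\DD(\cH)$ corresponds to the rational Tate module.

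We put $\cD = \DD(A[p^\infty])$ and $\cE = \DD(\cG)$. Writing $\one$ for the unit object, we have an $R$-equivariant exact sequence
\[
0 \longrightarrow \cD \longrightarrow \cE \longrightarrow M \otimes \one \longrightarrow 0 .
\]
If $\cM$ has constant slopes in $\{-1,0\}$, we let $\cM^\et$ be its maximal quotient of slope $0$. The functor $\cM \mapsto \cM^\et$ is exact, and we identify $\cD^\et$ with $T$ and $\cE^\et$ with $X$.

By Kedlaya's theorem~\cite{Ked04}, overconvergent $F$-isocrystals form a full subcategory of the convergent ones. This subcategory is stable under duals, kernels and cokernels, and hence under intersections of subobjects.

\begin{thm}
\label{thm:inputs}
\begin{enumerate}[label=(\arabic*)]
\item The $F$-isocrystals $\cD$ and $\cE$ are overconvergent.
\item The object $\cD$ is semisimple among overconvergent $F$-isocrystals, and $\End(\cD) = R$.
\item Let $\cM$ be an overconvergent $F$-isocrystal with constant slopes, and let $\cN \neq 0$ be a convergent subobject. Then $\cN$ is contained in an overconvergent subobject $\overline{\cN} \subseteq \cM$ such that $\cN$ and $\overline{\cN}$ have the same subobject of minimal slope.
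\end{enumerate}
\end{thm}

\begin{proof}
The group $\cG$ is Cartier dual to the $p$-divisible group of an extension of $A'$ by a torus, and (1) is proved in \cite[\S 4]{Amb23}. Assertion~(2) is \cite[Theorems~1.1 and~1.2]{Pal22}, where the statement on endomorphisms comes from~\cite[Theorem~2.6]{dJ98}. Assertion~(3) is \cite[Theorem~1.2.2]{DAd23}; over curves, it is essentially contained in~\cite{Tsu23}.
\end{proof}

By (2), every overconvergent subobject of $\cD^r$ has the form $\varepsilon\cD^r$ for an idempotent $\varepsilon \in \mathrm{M}_r(R)$. We use (3) through the following consequence.

\begin{cor}
\label{cor:hull}
Let $\cM$ be overconvergent, with constant slopes in $\{-1,0\}$.
\begin{enumerate}[label=(\arabic*)]
\item For every subobject $\cW \subseteq \cM^\et$, there is an overconvergent $\cM_1 \subseteq \cM$ with $\cM_1^\et = \cW$.
\item Every subobject of $\cM$ which is pure of slope $0$ is overconvergent.
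\end{enumerate}
\end{cor}

\begin{proof}
For (1), we may assume that $\cW \neq \cM^\et$. The dual $\cM^\vee$ has slopes in $\{0,1\}$, and $\cN = (\cM^\et/\cW)^\vee$ is a subobject of slope $0$. By Theorem~\ref{thm:inputs}.(3), the part of slope $0$ of $\overline{\cN}$ is $\cN$. So the surjection $\cM \to \overline{\cN}^\vee$ induces $\cM^\et \to \cM^\et/\cW$ on \'etale quotients. We take its kernel for $\cM_1$.

For (2), let $\cN \neq 0$ be such a subobject. The minimal slope of $\overline{\cN}$ is $0$, which is the largest slope allowed in $\cM$. Hence $\overline{\cN}$ is pure of slope $0$, and it equals $\cN$.
\end{proof}

\subsection{Points that admit special lifts}

\begin{lem}
\label{lem:nonsplit}
For every morphism $\one \to \cE$, the composite $\one \to \cE \to M \otimes \one$ is zero.
\end{lem}

\begin{proof}
After scaling, the morphism comes from a homomorphism $\Qp/\Zp \to \cG$, and the composite is given by some $P \in \Zp \otimes \Lambda$. For each $n$, we get a $K$-point of $\cG[p^n]$ above $P \bmod p^n$. If $P_n \in \Lambda$ is congruent to $P$ modulo $p^n$, such a point is an element $x \in A(K)$ with $p^n x = P_n$. Thus $P$ is divisible by every $p^n$ in the finitely generated module $\Zp \otimes A(K)$, and so $P = 0$.
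\end{proof}

\begin{prop}
\label{prop:lifts}
Let $\xi \in X$, and let $P$ be its image in $M$.
\begin{enumerate}[label=(\arabic*)]
\item If $\xi$ is fixed by $G$, then $eP = 0$.
\item If $\xi \in X^\sep$, then $e^\dagger P = 0$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $P \neq 0$.

For (1), Corollary~\ref{cor:hull}.(1) gives an overconvergent $\cN \subseteq \cE$ with $\cN^\et = \Qp\xi$. Its image in $M \otimes \one$ is $\Qp P \otimes \one$. The intersection $\cN \cap \cD$ is overconvergent, so it equals $\varepsilon\cD$ for an idempotent $\varepsilon \in R$. Its \'etale quotient is $\varepsilon T = \Qp\xi \cap T = 0$, which means that $e\varepsilon = 0$. The map $e : \cN \to \cE$ thus kills $\cN \cap \cD$, and it induces a morphism $\one \to \cE$ lifting $eP$. Lemma~\ref{lem:nonsplit} gives $eP = 0$.

For (2), the module $\varprojlim_n \cG[p^n](\Ks)$ is a $G$-stable submodule of $\widehat\Lambda$, so it is unramified over $C$. It is the Tate module of an \'etale $p$-divisible group $\cH$ over $C$. The tautological homomorphism $\cH \to \cG$ over $\Ks$ descends to $K$, and it extends to $C$ by \cite[Corollary~1.2]{dJ98}. Let $\cN$ be the image of $\DD(\cH)$ in $\cE$. It is pure of slope $0$, hence overconvergent by Corollary~\ref{cor:hull}.(2). Its image in $M \otimes \one$ is $M_0 \otimes \one$, for a subspace $M_0$ containing $P$.

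We write again $\cN \cap \cD = \varepsilon\cD$. This object is pure of slope $0$, so $\varepsilon$ kills the connected part of $A[p^\infty]$, and $e^\dagger\varepsilon = 0$. The map $e^\dagger : \cN \to \cE$ therefore factors through $M_0 \otimes \one$. We obtain a morphism $\one \to \cE$ lifting $e^\dagger P$, and we conclude by Lemma~\ref{lem:nonsplit}.
\end{proof}

\subsection{The size of the Galois group}

Let $\mathbf G$ be the Zariski closure of the image of $G$ in $\GL(X)$. We regard a linear map $\varphi : M \to T$ as an endomorphism of $X$ of square zero.

\begin{prop}
\label{prop:kummer}
The identity component of $\mathbf G$ contains $1 + \varphi$ for every $\varphi \in \Hom_R(M,T)$.
\end{prop}

\begin{proof}
We apply Corollary~\ref{cor:hull}.(1) to the powers of $\cD$. It shows that, for any $r$, every $G$-stable subspace of $T^r$ has the form $\varepsilon T^r$ for an idempotent $\varepsilon \in \mathrm M_r(R)$. In particular, the representation $T$ is semisimple.

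Let $W$ be the kernel of $\mathbf G \to \GL(T)$. The quotient $\mathbf G/W$ has a faithful semisimple representation in characteristic zero, so all its representations are semisimple. The group $\mathbf G$ commutes with $R$ and acts trivially on $M$. Hence $W$ is a closed subgroup of the vector group $\Hom_R(M,T)$. It is then a vector subspace, and in particular it is connected. We have to prove that $W = \Hom_R(M,T)$.

We choose a $\Qp$-basis $P_1, \ldots, P_r$ of $M$, and we use it to identify $\Hom_{\Qp}(M,T)$ with $T^r$. The subspace $W$ is $G$-stable because it is normal in $\mathbf G$, so $W = \varepsilon T^r$. Let $(a_1, \ldots, a_r)$ be a row of $1 - \varepsilon$, and put $P = \sum_i a_iP_i$. For $\varphi \in W$, we have $\varphi(P) = \sum_i a_i\varphi(P_i) = 0$. So $W$ acts trivially on the preimage of $\Qp P$ in $X$. This preimage is then a semisimple representation, and $P$ has a $G$-invariant lift. By Proposition~\ref{prop:lifts}.(1), we get $eP = 0$.

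Let now $\varphi$ be any element of $\Hom_R(M,T)$. Since $e$ is the identity on $T$, we have
\[
\sum_i a_i \varphi(P_i) = \varphi(P) = \varphi(eP) = 0 .
\]
This holds for every row of $1-\varepsilon$, so $\varphi \in W$.
\end{proof}

\section{Relations between heights}
\label{sec:relations}

\subsection{Linear relations}

\begin{prop}
\label{prop:key}
Let $t \in X \otimes X$. If $B(t)$ is fixed by an open subgroup of $G$, then the image of $t$ in $S$ is zero.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:formal}.(1), we have $gt - t \in \ker B$ for all $g$ in an open subgroup of $G$. This condition on $g$ is Zariski closed, so it holds on the identity component of $\mathbf G$. By Proposition~\ref{prop:kummer}, it holds for $g = 1 + u\varphi$, with $u \in \Qp$ and $\varphi \in \Hom_R(M,T)$. For such an element,
\[
gt - t = u\,(\varphi \otimes 1 + 1 \otimes \varphi)\,t + u^2\,(\varphi \otimes \varphi)\,t .
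\]
Letting $u$ vary, we find that $(\varphi \otimes 1 + 1 \otimes \varphi)\,t \in \ker B$. We write $t = \sum_i \xi_i \otimes \eta_i$, and we let $P_i$ and $Q_i$ be the images of $\xi_i$ and $\eta_i$ in $M$. We have obtained
\begin{equation}
\label{eq:variation}
\sum_i \Big( B\big(\varphi(P_i), \eta_i\big) + B\big(\xi_i, \varphi(Q_i)\big) \Big) = 0 .
\end{equation}

Let $f \in \Hom_R(M,R)$ and $\tau \in T$. We apply~\eqref{eq:variation} to $\varphi(P) = f(P)\tau$. By Lemma~\ref{lem:formal}.(2), it becomes
\[
B\Big( \sum_i \big( f(P_i)^\dagger \eta_i + f(Q_i)^\dagger \xi_i \big),\ \tau \Big) = 0 .
\]
As $\tau$ is arbitrary, the first argument lies in $X^\sep$ by Proposition~\ref{prop:separable}. Proposition~\ref{prop:lifts}.(2) then gives
\begin{equation}
\label{eq:points}
e^\dagger \sum_i \big( f(P_i)^\dagger Q_i + f(Q_i)^\dagger P_i \big) = 0 \qquad \text{for all } f \in \Hom_R(M,R).
\end{equation}

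The $R$-module $M$ is projective. So there are finitely many $m_j \in M$ and $f_j \in \Hom_R(M,R)$ such that $P = \sum_j f_j(P)\, m_j$ for all $P \in M$. Let $\equiv$ denote equality in $S$. For a central element $a \in R$, we have
\[
aeP \otimes Q \equiv \sum_j a m_j \otimes e^\dagger f_j(P)^\dagger Q .
\]
We put $d = \sum_i (P_i \otimes Q_i + Q_i \otimes P_i)$. The last formula and~\eqref{eq:points} show that $(ae \otimes 1)\,d \equiv 0$. Taking $a = 1$ and $a = e^\dagger$, we get
\[
(e \otimes 1)\,d \equiv 0 \qquad \text{and} \qquad (ee^\dagger \otimes 1)\,d \equiv 0 .
\]
Since $d$ is a symmetric tensor, we also have $(e^\dagger \otimes 1)\,d \equiv (1 \otimes e)\,d \equiv (e \otimes 1)\,d \equiv 0$. Finally, \eqref{eq:idempotent} reads $1 = e + e^\dagger - ee^\dagger$, so $d \equiv 0$. The class of $d$ is twice the image of $t$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thintro:linear}]
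Let $c \in M \otimes M$ be such that $h(c) \in Z_v$. We write $c = \sum_i c_i\, P_i \otimes Q_i$, with $c_i \in \Qp$ and $P_i, Q_i \in \Lambda$. By~\eqref{eq:hsigma}, there are $u_j \in \Qp$ and $x_j \in K^\times$ such that
\[
\sum_i c_i\, [\sigma(P_i,Q_i)] = \sum_j u_j\, [x_j] \qquad \text{in } \UU(K_v).
\]
We set $t = (\iota \otimes \iota)(c)$. By Proposition~\ref{prop:local}, the elements $B(t)$ and $\sum_j u_j [x_j]$ have the same image in $\UU(\Omega)$. By~\eqref{eq:injective}, they are equal in $\UU(\Ks)$. Hence $B(t)$ is fixed by $G$, and Proposition~\ref{prop:key} shows that $c$ vanishes in $S$.
\end{proof}

\subsection{Algebraic relations}
\label{ssec:algebraic}

\begin{proof}[Proof of Theorem~\ref{thintro:algebraic}]
Multiplying all the points by $N$ raises the $\sigma(P_i,Q_i)$ to the power $N^2$, up to $K^\times$. So we may assume that the points lie in $\Lambda$. For $\alpha \in \Z^m$, we put
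\[
y^\alpha = \prod_i \sigma(P_i,Q_i)^{\alpha_i} \qquad \text{and} \qquad t_\alpha = \sum_i \alpha_i\ \iota P_i \otimes \iota Q_i .
\]
We assume by contradiction that the monomials $y^\alpha$ are linearly dependent over $\Ks$. We choose a minimal dependent family $(y^\alpha)_{\alpha \in I}$, and a nontrivial relation $\sum_{\alpha \in I} a_\alpha y^\alpha = 0$. This relation is unique up to a scalar, all the $a_\alpha$ are nonzero, and $I$ contains two distinct elements $\beta$ and $\gamma$.

We fix $n$. By Proposition~\ref{prop:local}, we can write $a_\alpha y^\alpha = b_\alpha\, \omega_\alpha^{p^n}$ with $b_\alpha \in (\Ks)^\times$ and $\omega_\alpha \in \Omega^\times$. Then $(b_\alpha)_{\alpha \in I}$ spans the space of $\Ks$-linear relations between the $\omega_\alpha^{p^n}$. Since $\Omega/\Ks$ is separable, the fields $\Omega^{p^n}$ and $\Ks$ are linearly disjoint over $(\Ks)^{p^n}$. The $\omega_\alpha^{p^n}$ therefore satisfy a nontrivial relation with coefficients in $(\Ks)^{p^n}$. It follows that $b_\beta/b_\gamma$ is a $p^n$-th power, and so $(a_\beta/a_\gamma)\, y^{\beta-\gamma}$ is a $p^n$-th power in $\Omega$.

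This holds for all $n$, so $[y^{\beta-\gamma}] = [a_\gamma/a_\beta]$ in $\UU(\Omega)$. By Proposition~\ref{prop:local} and~\eqref{eq:injective}, we get $B(t_{\beta-\gamma}) = [a_\gamma/a_\beta]$ in $\UU(\Ks)$. The right-hand side is fixed by an open subgroup of $G$. By Proposition~\ref{prop:key}, the element $\sum_i (\beta_i - \gamma_i)\, P_i \otimes Q_i$ vanishes in $S$. This contradicts the hypothesis.
\end{proof}

\subsection{The regulator}

We return to an arbitrary finite separable extension $K/k$, with $v$ a place of $k$. We still write $M = \Qp \otimes A(K)$. Let $\NT_K$ be the N\'eron--Tate pairing of $(A,\lambda)$ over $K$, divided by $\log p$ so that its values are rational. We extend it to a $\Qp$-bilinear form on $M$. It is non-degenerate, and it factors through $S$.

\begin{prop}
\label{prop:NT}
If $c \in M \otimes M$ satisfies $h(c) \in Z_v$, then $\NT_K(c) = 0$.
\end{prop}

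\begin{proof}
Let $L$ be a Galois closure of $K/k$, and let $u$ be a place of $L$ above $v$. The $k$-embeddings $\nu : K \to L$ are in bijection with the pairs formed by a place $w \mid v$ of $K$ and a $k_v$-embedding $K_w \to L_u$. We consider the abelian variety $\tilde A = \prod_\nu A^\nu$ over $L$, with the product polarization.

For semistable reduction, the identity component of the N\'eron model commutes with base change. So $\tilde A$ has ordinary reduction at $u$, and on the factor $A^\nu$ the section $s_u$ is the base change of $s_w$. For points $P$ and $Q$ which reduce to the origin at all $w \mid v$, we thus have
\[
\prod_{w \mid v} N_{K_w/k_v}\, \sigma_w(P,Q) = \prod_\nu \sigma_u(\nu P, \nu Q) \qquad \text{in } L_u^\times/L^\times .
\]
We put $\tilde c = \sum_\nu (\nu \otimes \nu)(c)$. The natural map $\Gamma_v \to \Gamma_u$ sends $Z_v$ into $Z_u$. By~\eqref{eq:hsigma}, the height of $\tilde c$ for $(\tilde A, u)$ therefore lies in $Z_u$. Theorem~\ref{thintro:linear} shows that $\tilde c$ vanishes in the space $S$ attached to $\tilde A$. Hence
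\[
0 = \NT_L(\tilde c) = [K:k] \cdot [L:K] \cdot \NT_K(c). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thintro:schneider}]
By Proposition~\ref{prop:NT}, there is a linear form $\ell$ on $\Gamma_v/Z_v$ such that $\ell \circ h = \NT_K$. The induced map $\Sym^r(\Gamma_v/Z_v) \to \Qp$ sends the regulator to $\det\big(\NT_K(P_i,P_j)\big)$, which is nonzero. Similarly, the kernel of the pairing modulo $Z_v$ is contained in the kernel of $\NT_K$, which is zero. Both statements remain true modulo any smaller subspace $Z$.
\end{proof}

We finish with the case of a single $\Zp$-extension. We call a linear form $\ell : \Gamma_v \to \Qp$ \emph{continuous} if its restriction to the compact module $\varprojlim_n k_v^\times/(k_v^\times)^{p^n}$ is continuous. Up to scalars, the nonzero continuous forms correspond to the $\Zp$-extensions of $k$ unramified outside $v$. The height pairing of such an extension is $\ell \circ h$, and a place $u \neq v$ splits completely in it if and only if $\ell([g_u]) = 0$.

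\begin{cor}
\label{cor:Zp}
Let $\Sigma$ be a finite set of places of $k$ which does not contain $v$.
\begin{enumerate}[label=(\arabic*)]
\item There is a $\Zp$-extension of $k$, unramified outside $v$ and totally split at $\Sigma$, whose height pairing on $\Qp \otimes A(K)$ is non-degenerate.
\item If $K = k$, every linear form on $S$ is equal to $\ell \circ h$ for a continuous form $\ell$ which kills $[g_u]$ for all $u \in \Sigma$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $E \subseteq \Gamma_v$ be the finite-dimensional subspace spanned by the values of $h$ and by the $[g_u]$ with $u \in \Sigma$. The compact module above is a countably infinite product of copies of $\Zp$, and finitely many coordinates suffice to separate the points of $E$. So every linear form on $E$ extends to a nonzero continuous form on $\Gamma_v$. For (1), Proposition~\ref{prop:NT} provides a form on $E$ which kills these $[g_u]$ and sends $h$ to $\NT_K$. For (2), we use Theorem~\ref{thintro:linear} in the same way.
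\end{proof}

\begin{rem}
The same argument gives a $\Zp$-extension whose height pairing vanishes identically. Non-degeneracy therefore cannot hold for every $\Zp$-extension inside the Carlitz tower, as soon as $A(K)$ is infinite. Theorem~\ref{thintro:schneider} says that the extensions for which it fails are cut out by one nonzero polynomial of degree $r$ in $\ell$.
\end{rem}

\end{document}
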